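\documentclass{article}

\usepackage{amsthm, amsmath, amssymb, hyperref}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=30mm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Mtilde}{\widetilde{M}}
\newcommand{\Stilde}{\widetilde{S}}
\newcommand{\Ltilde}{\widetilde{\Lambda}}
\newcommand{\step}[1]{\medskip\noindent\textsc{Step #1:}}

\title{Rigidity of divergent Reeb flows}
\author{Claude}
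\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Reeb flow on a fiberwise star-shaped hypersurface over a closed negatively curved manifold is orbitally equivalent to the geodesic flow if and only if it is divergent. This removes the hypothesis of coarse minimality from a theorem of Bramham and de Pooter \cite{BdP}. We construct divergent Reeb flows that are not coarsely minimal, and we show that for a general Reeb flow a geodesic need not be shadowed by any trajectory. The main tools are equivariant symplectic homology and a closing lemma for orbits of odd fixed point index.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Description of main results}
Throughout, $(M,g)$ is a closed connected Riemannian manifold of dimension $n\geq 2$ with negative sectional curvature. Every fiberwise star-shaped hypersurface $S\subset T^*M$ carries a Reeb flow $\phi^t$. For the unit co-sphere bundle $S_g$ this is the geodesic flow $\phi_g^t$. We ask for which $S$ the two flows are \emph{orbitally equivalent}, that is, related by a homeomorphism $S\to S_g$ taking oriented orbits to oriented orbits.

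Using work of Morse \cite{Mo}, Gromov \cite{Gr} found such a homeomorphism when $S$ comes from a second metric of negative curvature. Knieper \cite{Kn} treated metrics without conjugate points. Bramham and de Pooter \cite[Theorem 1]{BdP} reached hypersurfaces with non-convex fibers, under two hypotheses. The first is that the flow is \emph{divergent}: over the universal cover $\Mtilde$, no two distinct trajectories travel side by side at bounded distance for all time (Definition \ref{D:divergent}). The second is that it is \emph{coarsely minimal}: after its end times are moved by a uniformly bounded amount, every trajectory segment has least action among the homotopic Reeb chords between the same two fibers. The second hypothesis is what makes the trajectories quasi-geodesics, and so produces a map $S\to S_g$. Divergence is used in \cite{BdP} only to see that this map is injective.

Our main result is that no minimality assumption is needed.

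\begin{introtheorem}\label{T:intro main}
Let $S\subset T^*M$ be any fiberwise star-shaped hypersurface. The Reeb flow on $S$ is orbitally equivalent to the geodesic flow of $g$ if and only if it is divergent.
\end{introtheorem}

Theorem \ref{T:main} gives the full statement. It includes the fact that all trajectories of a divergent Reeb flow are quasi-geodesics with uniform constants, although the definition of divergence involves no rate of escape. The next result shows that Theorem \ref{T:intro main} covers strictly more flows than \cite[Theorem 1]{BdP}.

\begin{introtheorem}\label{T:intro not CM}
If $M$ is orientable, there is a fiberwise star-shaped hypersurface in $T^*M$ whose Reeb flow is divergent and not coarsely minimal.
\end{introtheorem}

For an arbitrary Riemannian metric on $M$, every $g$-geodesic is shadowed by a minimal geodesic \cite{Mo,Kl}, and there is a similar result for convex Lagrangians \cite{BG}. One might hope that every Reeb flow likewise has an invariant set that shadows the whole geodesic flow. This is false.

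\begin{introtheorem}\label{T:intro plug}
Suppose $M$ is orientable and $n\geq 3$. There are a geodesic $c$ in $\Mtilde$ and fiberwise star-shaped hypersurfaces $S$, arbitrarily $C^0$-close to $S_g$, such that no Reeb trajectory of $S$ shadows $c$.
\end{introtheorem}

So divergence has to be used already to construct the shadowing trajectories in Theorem \ref{T:intro main}.

By \cite{Gr}, the geodesic flow in negative curvature is determined up to orbital equivalence by the fundamental group. Coarse minimality can therefore also be dropped from \cite[Corollary 3]{BdP}:

\begin{introcorollary}
Divergent Reeb flows over two closed negatively curved manifolds with isomorphic fundamental groups are orbitally equivalent.
\end{introcorollary}

Divergent flows are expansive (Proposition \ref{P:expansive}). For $n=2$ this connects Theorem \ref{T:intro main} with the structure theory of expansive flows on $3$-manifolds, due to Inaba--Matsumoto \cite{IM} and Paternain \cite{Pa}. In particular Brunella \cite{Br}, extending Ghys \cite{Gh}, classified expansive flows on Seifert manifolds. These methods are specific to dimension three, and the main content of Theorem \ref{T:intro main} is the case $n\geq 3$. We do not know whether, in that case, divergence can be weakened to expansiveness.

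\subsection{Outline of the proof}
We work with closed orbits in place of chords. Suppose the flow is divergent, so that each free homotopy class contains at most one closed orbit.

First, symplectic homology shows that each primitive class does contain a closed orbit. Its period is at most a fixed multiple of the length of the closed geodesic, and its fixed point index is odd (Section \ref{S:Floer}).

This estimate concerns a full period, and the central step is to pass from it to arbitrary segments (Section \ref{S:QG}). Cut a closed orbit into two arcs. Its index modulo $2$ is an intersection number of two homology classes, one for each arc. By expansiveness these classes lie in finitely many finite groups. Hence one arc can be exchanged for an arc of bounded length without changing the index, and a closed orbit survives the exchange. The period estimate for this new orbit says that the ends of the other arc are far apart in $\Mtilde$.

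Finally, Gromov's construction maps a compact invariant set $\Lambda\subset S$, which contains all closed orbits, homeomorphically onto $S_g$. Invariance of domain then gives $\Lambda=S$ (Section \ref{S:main}). Theorems \ref{T:intro not CM} and \ref{T:intro plug} are proved in Section \ref{S:examples}.

\subsection{A word on notation}
We write $\Gamma=\pi_1(M)$, and $\Stilde,\Stilde_g\subset T^*\Mtilde$ for the preimages of $S,S_g$. All foot point projections are called $\pi$. The letter $d$ denotes distance: on $\Mtilde$ for the lift of $g$, and on $S$ and $\Stilde$ for a fixed Riemannian metric on $S$ and its lift. Geodesics have unit speed, and $\dot c$ is the trajectory of $\phi_g^t$ over the geodesic $c$.

\section{Basic notions}

\subsection{Reeb flows and their closed orbits}\label{S:closed}
A fiberwise star-shaped hypersurface is the smooth boundary $S$ of a compact domain $W\subset T^*M$ containing the zero section in its interior, such that each ray from the origin of a fiber meets $S$ once and transversally. The Liouville form restricts to a contact form $\lambda$ on $S$, whose Reeb flow is $\phi^t$. Radial projection identifies $S$ with $S_g$ and preserves the fibers. The contact forms on $S_g$ that arise in this way are all the positive multiples of the standard one. Note that $S$ is connected.

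A \textbf{closed orbit} is a trajectory together with a period $T>0$, not necessarily the least one, up to time shift. Its \textbf{class} is the free homotopy class of its projection to $M$. For a non-trivial class $\alpha$, represented by $\sigma\in\Gamma$, put
\[
\ell(\alpha)=\min_{q\in\Mtilde}d(q,\sigma q).
\]
We use the following standard consequences of negative curvature \cite{BH,FH,Kn}. The group $\Gamma$ is infinite and has no non-trivial cyclic normal subgroup. Every non-trivial class is a positive power of a \textbf{primitive} class, meaning one that is not a proper power, and $\ell(\alpha^k)=k\ell(\alpha)$. Each non-trivial class $\alpha$ contains exactly one closed orbit of $\phi^t_g$, which is non-degenerate and has period $\ell(\alpha)$. These orbits are dense in $S_g$.

A closed orbit is \textbf{isolated} if it gives an isolated fixed point of its Poincar\'e map. It is \textbf{odd} if, in addition, the index of this fixed point is odd. If $x$ is a fixed point of a map $P$ and is isolated as a fixed point of $P^2$, then by Dold's congruence \cite{Do}
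\begin{equation}\label{E:Dold}
\operatorname{ind}(P^2,x)\equiv\operatorname{ind}(P,x)\pmod 2.
\end{equation}

\subsection{Quasi-geodesics and Morse's Lemma}
A curve $\eta:\R\to\Mtilde$ is an $(A,a)$-\textbf{quasi-geodesic} if
\[
A^{-1}|t-s|-a\leq d(\eta(s),\eta(t))\leq A|t-s|+a\qquad\forall s,t\in\R.
\]

\begin{theorem}[Morse's Lemma, see \cite{BH,Kn}]\label{T:Morse}
For all $A,a$ there is $R>0$ with the following property. Each $(A,a)$-quasi-geodesic $\eta$ has distinct endpoints $\eta(\pm\infty)\in\partial\Mtilde$, and lies within Hausdorff distance $R$ of the unique geodesic joining them.
\end{theorem}

\subsection{Divergent Reeb flows}\label{S:divergent}
Call two curves $\eta_0,\eta_1:\R\to\Mtilde$ \textbf{parallel} if there is an increasing homeomorphism $h:\R\to\R$ with
\[
\sup_{t\in\R}d\big(\eta_0(t),\eta_1(h(t))\big)<\infty.
\]
This is an equivalence relation. Trajectories in $\Stilde$ are called parallel if their projections are. A trajectory \textbf{shadows} a geodesic $c$ if its projection is parallel to $c$.

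\begin{definition}\label{D:divergent}
The Reeb flow on $S$ is \textbf{divergent} if any two parallel trajectories in $\Stilde$ agree up to time shift.
\end{definition}

\begin{remark}
In \cite{BdP} divergence is phrased in terms of infinite Hausdorff distance, and it is used as injectivity of the shadowing map. We have made the direction of time explicit, which is necessary because a geodesic and its reverse have the same image. Parallel curves are at finite Hausdorff distance, so this does not strengthen the hypothesis. Two quasi-geodesics are parallel exactly when they have the same ordered pair of endpoints. Thus, for coarsely minimal flows, Definition \ref{D:divergent} says precisely that the shadowing map of \cite{BdP} is injective.
\end{remark}

\begin{lemma}\label{L:basic}
Suppose the Reeb flow is divergent.
\begin{enumerate}
\item[(a)] No trajectory in $\Stilde$ is bounded in forward time or in backward time. In particular no closed orbit has trivial class.
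\item[(b)] Each class contains at most one closed orbit. In particular all closed orbits are isolated.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The limit set of a bounded half-trajectory contains a bounded trajectory $\gamma$. All $\Gamma$-translates of $\gamma$ are parallel to it, so $\gamma(\R)$ is $\Gamma$-invariant. But orbits of $\Gamma$ are unbounded.

(b) Two closed orbits in the class of $\sigma$ have lifts with $\gamma_i(t+T_i)=\sigma\gamma_i(t)$ for $i=0,1$. These are parallel, with $h(t)=tT_1/T_0$, so they agree up to time shift. They are injective by (a), so $T_0=T_1$.
\end{proof}

We also need local sections. For $z\in S$ put
\[
\Sigma_z(r)=\exp_z\{v\in\ker\lambda_z : |v|\leq r\}.
\]
Fix $r_0>0$ so small that, for every $z$, the set $\Sigma_z(r_0)$ is an embedded disc and $(s,y)\mapsto\phi^s(y)$ embeds $[-r_0,r_0]\times\Sigma_z(r_0)$ in $S$. Two different times at which a trajectory meets $\Sigma_z(r_0)$ then differ by more than $r_0$. Near the diagonal of $S\times S$ there is a smooth function $\tau$ with
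\[
\phi^{\tau(z,y)}(y)\in\Sigma_z(r_0),\qquad \tau(z,z)=0.
\]
We use the same notation in $\Stilde$.

\begin{proposition}\label{P:expansive}
If the Reeb flow is divergent, there is $\epsilon_0>0$ with the following property. Let $\gamma,\gamma'$ be trajectories in $S$, and let $h:\R\to\R$ be continuous with $d(\gamma(t),\gamma'(h(t)))\leq\epsilon_0$ for all $t$. Then $\gamma'(h(0))=\gamma(s)$ for some $|s|<r_0$.
\end{proposition}

This is expansiveness in the sense of Bowen and Walters \cite{BW}. The issue is to exclude that a trajectory follows itself closely with a large time lag. We do so in Appendix \ref{S:appendix}.

\section{Equivariant symplectic homology in a primitive class}\label{S:Floer}

\subsection{The homology groups}
Fix a primitive class $\alpha$. Let $W\subset T^*M$ be a fiberwise star-shaped domain with non-degenerate Reeb flow. For $a>0$ let $CH^a(W)$ be the summand in class $\alpha$ of its positive $S^1$-equivariant symplectic homology, with rational coefficients and action at most $a$ \cite{Vi,BO}. There are natural maps $\iota:CH^a(W)\to CH^b(W)$ for $a\leq b$. We ignore the grading and use only the following properties.

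\begin{enumerate}
\item[(H1)] $CH^a(W)$ is the homology of a complex of $\Q$-vector spaces with one generator for each closed orbit in class $\alpha$ of period at most $a$. If no such orbit has period in $(a,b]$, then $\iota:CH^a(W)\to CH^b(W)$ is an isomorphism.
\item[(H2)] An inclusion $W\subset\operatorname{int}W'$ induces a transfer map $CH^a(W')\to CH^a(W)$, and these maps are functorial.
\item[(H3)] Fiberwise scaling gives isomorphisms $CH^a(rW)\cong CH^{a/r}(W)$. For $r<r'$ they identify the transfer map of $rW\subset r'W$ with $\iota:CH^{a/r'}(W)\to CH^{a/r}(W)$.
\end{enumerate}

See \cite[Proposition 3.1]{GH} for the splitting into classes and the filtration, \cite[Lemma 2.1]{GU} for the complex, and \cite[Section 4]{Gu} and \cite[Section 2]{GU} for transfer and scaling. In general only the so-called good orbits are generators. In a primitive class all orbits are simple, hence good. The assumption $c_1|_{\pi_2(W)}=0$ made in these references holds because $\pi_2(W)=0$.

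\subsection{Periods and indices}
Now let $S=\partial W$ be arbitrary, possibly degenerate, and let $W_g$ be the unit co-disc bundle. Fix $C>1$ with
\begin{equation}\label{E:C}
C^{-1}W_g\subset\operatorname{int}W,\qquad W\subset\operatorname{int}(CW_g).
\end{equation}
We compare $W$ with $W_g$ by a sandwich argument, in the manner of Macarini and Schlenk \cite{MS}.

\begin{proposition}\label{P:odd}
Every primitive class $\alpha$ contains a closed Reeb orbit of period at most $C\ell(\alpha)$. If this is the only closed orbit in $\alpha$, then it is odd.
\end{proposition}
\begin{proof}
Write $\ell=\ell(\alpha)$. Choose non-degenerate domains $W_k$ which satisfy \eqref{E:C} and whose boundaries converge to $S$ in $C^\infty$. By (H2) and (H3), the inclusions $C^{-3}W_k\subset C^{-2}W_g\subset C^{-1}W_k\subset W_g$ give maps
\begin{equation}\label{E:sandwich}
CH^{a}(W_g)\longrightarrow CH^{Ca}(W_k)\longrightarrow CH^{C^2a}(W_g)\longrightarrow CH^{C^3a}(W_k),
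\end{equation}
in which the composition of two consecutive arrows is $\iota$. For $a\geq\ell$ the first composition is an isomorphism $\Q\to\Q$ by (H1), so $CH^{Ca}(W_k)\neq0$. Taking $a=\ell$ gives a closed orbit on $\partial W_k$ in class $\alpha$ of period at most $C\ell$. A subsequence converges to a closed orbit $\gamma$ on $S$ with the same properties.

Suppose $\gamma$ is the only closed orbit in $\alpha$, and take $a=2\ell$. As $k\to\infty$, all closed orbits on $\partial W_k$ in class $\alpha$ of period at most $2C^3\ell$ converge to $\gamma$, together with their periods. For large $k$ none of these periods lies in $(2C\ell,2C^3\ell]$. So the second composition in \eqref{E:sandwich} is also an isomorphism. It factors through $\Q$, and therefore
\[
\dim CH^{2C\ell}(W_k)=1.
\]
By (H1) the number of closed orbits on $\partial W_k$ in class $\alpha$ of period at most $2C\ell$ is odd. Since $\gamma$ is simple, these orbits correspond bijectively to the fixed points of the perturbed Poincar\'e map in a small disc transverse to $\gamma$. Each of these has index $\pm1$, and the indices add up to the index of $\gamma$.
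\end{proof}

\begin{corollary}\label{C:period}
Suppose the Reeb flow is divergent. Then every non-trivial class $\alpha$ contains exactly one closed orbit, and its period is at most $C\ell(\alpha)$. For every simple closed orbit and every $j\geq0$, the $2^j$-th iterate is odd.
\end{corollary}
\begin{proof}
Write $\alpha=\alpha_0^k$ with $\alpha_0$ primitive. Proposition \ref{P:odd} gives an orbit in $\alpha_0$, whose $k$-th iterate lies in $\alpha$ and has period at most $Ck\ell(\alpha_0)=C\ell(\alpha)$. By Lemma \ref{L:basic} these are all the closed orbits. In particular simple orbits have primitive class, so they are odd. Now apply \eqref{E:Dold} repeatedly.
\end{proof}

\section{Closed orbits of divergent flows project to uniform quasi-geodesics}\label{S:QG}
In this section the Reeb flow is divergent. Our aim is the following.

\begin{theorem}\label{T:QG}
There is $D>0$ such that every trajectory $\gamma:\R\to\Stilde$ which covers a closed orbit satisfies
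\begin{equation}\label{E:QG}
d\big(\pi\gamma(s),\pi\gamma(t)\big)\geq\frac{|t-s|}{2C}-D\qquad\forall s,t\in\R.
\end{equation}
\end{theorem}

An expansive flow need not have the shadowing property, so the usual closing lemma is not available. We use homology as a substitute. That expansiveness imposes finiteness on fixed point indices is an idea of Fried \cite{Fr}. The pigeonhole argument at the end of Section \ref{S:replace} is the one familiar from finite automata.

\subsection{Chains and their tracks}
Fix a small $\epsilon>0$. For $z,z'\in S$ with $d(\phi^1(z),z')\leq\epsilon$ there is a holonomy map
\[
f_{z,z'}:\Sigma_z(\epsilon)\to\Sigma_{z'}(r_0),\qquad y\mapsto\phi^{1+\tau(z',\phi^1(y))}(y).
\]
Its flow time is $1+O(\epsilon)$, which we may assume lies in $[1/2,2]$. For $\delta\leq\epsilon$, a \textbf{$\delta$-chain} is a finite or infinite sequence $(z_i)$ in $S$ with $d(\phi^1(z_i),z_{i+1})\leq\delta$. A \textbf{track} of this chain is a sequence $(y_i)$ with
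\[
y_i\in\Sigma_{z_i}(\epsilon),\qquad y_{i+1}=f_{z_i,z_{i+1}}(y_i).
\]
The trajectory segments through two tracks of one chain are $O(\epsilon)$-close after a piecewise linear change of time. We take $\epsilon$ so small that this distance is less than $\epsilon_0$ and less than the injectivity radius of $S$.

\begin{lemma}\label{L:isolation}
\begin{enumerate}
\item[(a)] A bi-infinite $\epsilon$-chain has at most one track.
\item[(b)] There are $L\in\N$ and $\delta\in(0,\epsilon]$ such that every track of a $\delta$-chain $(z_i)_{|i|\leq L}$ satisfies $y_0\notin\partial\Sigma_{z_0}(\epsilon)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For two tracks, Proposition \ref{P:expansive} gives $y_i'=\phi^s(y_i)$ with $|s|<r_0$. Both points lie on $\Sigma_{z_i}(r_0)$, so $s=0$.

(b) Otherwise let $L\to\infty$ and $\delta\to0$, and pass to a limit. We get a bi-infinite chain with $z_{i+1}=\phi^1(z_i)$ and a track with $y_0\in\partial\Sigma_{z_0}(\epsilon)$. The chain is also a track of itself, which contradicts (a).
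\end{proof}

\subsection{Replacing a word by a short one}\label{S:replace}
Fix $L$ and $\delta$ as in Lemma \ref{L:isolation}, and a finite set $\mathcal A\subset S$ which is $\delta'$-dense for some $\delta'\ll\delta$. A \textbf{word} of length $|u|=k$ is a $\delta$-chain $u=(z_0,\dots,z_k)$ in $\mathcal A$. Put $\nu=2n-2$. For each $z\in\mathcal A$ identify $\Sigma_z(\epsilon)$ with the closed $\epsilon$-ball $B\subset\R^\nu$.

A track of $u$ is determined by its initial point. Let $K_u\subset B$ be the compact set of these initial points, and let $f_u:K_u\to B$ assign the terminal point. Let $U_u\subset K_u$ correspond to the tracks that never meet $\partial B$. This set is open in $\R^\nu$.

A pair of words $(u,v)$ is \textbf{cyclic} if $|u|,|v|\geq2L$ and each word begins with the last letter of the other. It defines a periodic chain $\dots uvuv\dots$. If this chain has a track, then by Lemma \ref{L:isolation} the track is unique, hence periodic, and it avoids $\partial B$. It describes a closed orbit with Poincar\'e map $f_v\circ f_u$. Let $I(u,v)\in\Z_2$ be the index of this orbit modulo $2$, and put $I(u,v)=0$ if there is no track.

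\begin{proposition}[Closing lemma]\label{P:replace}
There is $N\in\N$ such that for each cyclic pair $(u,v)$ there is a cyclic pair $(u',v)$ with $|u'|\leq N$ and $I(u',v)=I(u,v)$.
\end{proposition}
\begin{proof}
The \textbf{type} of $(u,v)$ is the list of four words formed by the first and last $2L$ steps of $u$ and of $v$. There are finitely many types.

\step{1} We attach two polyhedral pairs in $\R^{2\nu}$ to each type.

Let $X\subset B\times B$ consist of the points $(x,y)$ such that $x$ is the initial point of a track of the first $2L$ steps of $u$, and $y$ is the terminal point of a track of the last $2L$ steps of $u$. Let $X'\subset X$ be the subset where the first track meets $\partial B$ at most $L$ steps after $x$, or the second meets $\partial B$ at most $L$ steps before $y$. Define $(Y,Y')$ in the same way from $v$, but with the two factors interchanged. These compact sets depend only on the type.

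We claim that
\begin{equation}\label{E:disjoint}
X'\cap Y=\varnothing=X\cap Y'.
\end{equation}
Indeed, if $(x,y)\in X\cap Y$, then the track ending at $x$ and the track starting at $x$ join to a track of $4L$ steps with midpoint $x$. By Lemma \ref{L:isolation}(b) it does not meet $\partial B$ within $L$ steps of $x$. The same holds at $y$, so $(x,y)\notin X'\cup Y'$.

Using a fine cubical grid, choose compact polyhedral neighborhoods $\hat X'\subset\hat X$ of $X'\subset X$ and $\hat Y'\subset\hat Y$ of $Y'\subset Y$ which still satisfy \eqref{E:disjoint}. Subtraction in $\R^{2\nu}$ is then a map of pairs $(\hat X,\hat X')\times(\hat Y,\hat Y')\to(\R^{2\nu},\R^{2\nu}\setminus0)$. Together with the cross product it gives a pairing of finite groups
\begin{equation}\label{E:pairing}
\langle\cdot,\cdot\rangle:H_\nu(\hat X,\hat X';\Z_2)\times H_\nu(\hat Y,\hat Y';\Z_2)\longrightarrow H_{2\nu}(\R^{2\nu},\R^{2\nu}\setminus0;\Z_2)=\Z_2.
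\end{equation}

\step{2} We attach homology classes to $u$ and to $v$.

The map $G_u(x)=(x,f_u(x))$ sends $K_u$ into $X$. By Lemma \ref{L:isolation}(b), a track of $u$ can meet $\partial B$ only within $L$ steps of one of its ends. So $G_u$ sends $K_u\setminus U_u$ into $X'$. It follows that
\[
\{x\in K_u: G_u(x)\notin\operatorname{int}\hat X'\}
\]
is a compact subset of $U_u$. Choose a compact $\nu$-manifold with boundary $Q_u\subset U_u$, possibly empty, which contains this set in its interior. Then $G_u$ maps $(Q_u,\partial Q_u)$ to $(\hat X,\hat X')$, and we put
\[
[u]=(G_u)_*[Q_u,\partial Q_u]\in H_\nu(\hat X,\hat X';\Z_2).
\]
We make one choice of $Q_u$ for each word and each type, so that $[u]$ depends on $v$ only through the type. In the same way, $G_v(y)=(f_v(y),y)$ defines $Q_v$ and a class $[v]\in H_\nu(\hat Y,\hat Y';\Z_2)$.

\step{3} We show that $I(u,v)=\langle[u],[v]\rangle$.

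By naturality, $\langle[u],[v]\rangle$ is the degree modulo $2$ over $0$ of the map
\[
\Delta(x,y)=G_u(x)-G_v(y)=\big(x-f_v(y),\,f_u(x)-y\big)
\]
on $Q_u\times Q_v$. The zeros of $\Delta$ in $K_u\times K_v$ correspond to the tracks of the periodic chain, so there is at most one. At a zero, the point $G_u(x)=G_v(y)$ lies in $X\cap Y$, hence outside $\hat X'\cup\hat Y'$. So the zero is interior to $Q_u\times Q_v$. Near it we use the coordinates $x$ and $w=f_u(x)-y$. The maps
\[
(x,w)\mapsto\big(x-f_v(f_u(x)-sw),\,w\big),\qquad s\in[0,1],
\]
all have the same isolated zero, and they join $(\mathrm{id}-f_v\circ f_u)\times\mathrm{id}$ to $\Delta$. Thus the local degree of $\Delta$ agrees modulo $2$ with the fixed point index of $f_v\circ f_u$.

\step{4} We choose $N$.

Only finitely many pairs consisting of a type and a class $[u]$ occur. For each of them select one cyclic pair $(u',v')$ which realizes it, and let $N$ be the largest of the lengths $|u'|$. Given $(u,v)$, take the selected pair $(u',v')$ of the same type with $[u']=[u]$. Then $(u',v)$ is also cyclic of this type, and Step 3 gives $I(u',v)=\langle[u'],[v]\rangle=I(u,v)$.
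\end{proof}

\subsection{Proof of Theorem \ref{T:QG}}
We may assume $s=0<t$. Let $\bar\gamma$ be the projection of $\gamma$ to $S$, and put $k=\lceil t\rceil+2L$. By Corollary \ref{C:period} there are arbitrarily large periods $T$ for which the closed orbit $(\bar\gamma,T)$ is odd. Put $m=\lfloor T\rfloor$, and choose $z_i\in\mathcal A$ within $\delta'$ of $\bar\gamma(iT/m)$, with $z_{i+m}=z_i$. Then
\[
d(\phi^1(z_i),z_{i+1})=O(\delta')+O(1/m).
\]
So for large $T$ the sequence $(z_i)$ is a $\delta$-chain, and $m\geq k+2L$. The points where $\bar\gamma$ meets $\Sigma_{z_i}(\epsilon)$, at times $iT/m+O(\delta')$, form a track. The words
\[
v=(z_0,\dots,z_k),\qquad u=(z_k,\dots,z_m)
\]
therefore form a cyclic pair with $I(u,v)=1$.

Proposition \ref{P:replace} gives a word $u'$ with $|u'|\leq N$ and $I(u',v)=1$. In particular the chain $\dots vu'vu'\dots$ has a track. It describes a closed orbit of some period $T'\geq k/2\geq t/2$. The class $\alpha'$ of this orbit is non-trivial by Lemma \ref{L:basic}.

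Parametrize the new orbit from the beginning of $v$, and let $\gamma'$ be its lift to $\Stilde$ that starts near $\gamma(0)$. During the first $k$ steps both orbits follow tracks of $v$. They remain close in $S$, and hence their lifts remain close in $\Stilde$. At the end of these steps the parameter of $\gamma$ is within $2L+3$ of $t$, and the parameter of $\gamma'$ is within $2N$ of $T'$. Since the flow has bounded speed,
\[
\ell(\alpha')\leq d\big(\pi\gamma'(0),\pi\gamma'(T')\big)\leq d\big(\pi\gamma(0),\pi\gamma(t)\big)+D,
\]
where $D$ does not depend on $\gamma$ or $t$. On the other hand $t/2\leq T'\leq C\ell(\alpha')$ by Corollary \ref{C:period}. This proves \eqref{E:QG}. \qed

\section{Proof of main result}\label{S:main}
The following statement contains Theorem \ref{T:intro main}.

\begin{theorem}\label{T:main}
For a fiberwise star-shaped hypersurface $S\subset T^*M$ the following are equivalent.
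\begin{enumerate}
\item[(i)] The Reeb flow on $S$ is divergent.
\item[(ii)] There is a homeomorphism $F:S\to S_g$ taking oriented orbits of $\phi^t$ to oriented orbits of $\phi^t_g$.
\end{enumerate}
If they hold, then all trajectories in $\Stilde$ project to quasi-geodesics with the same constants. Moreover $F$ can be chosen with a $\Gamma$-equivariant lift that maps each trajectory onto the trajectory of the geodesic it shadows.
\end{theorem}
\begin{proof}
In Steps 1--4 we assume (i). Step 2 is Gromov's averaging construction \cite{Gr}, see also \cite{Kn,BdP}.

\step{1} We define a compact invariant set $\Lambda\subset S$ on which Morse's Lemma applies.

Let $\Ltilde\subset\Stilde$ be the union of all trajectories that satisfy \eqref{E:QG}. It is closed and invariant under $\Gamma$ and the flow, so it covers a compact invariant set $\Lambda\subset S$. By Theorem \ref{T:QG}, $\Lambda$ contains all closed orbits.

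The flow has bounded speed, so the trajectories in $\Ltilde$ project to quasi-geodesics with the same constants. Let $R$ be given by Theorem \ref{T:Morse}. For $z\in\Ltilde$ let $c_z$ be the geodesic with the same ordered endpoints as $t\mapsto\pi\phi^t(z)$, parametrized so that $c_z(0)$ is its point nearest to $\pi(z)$. Let $c_z(b(t,z))$ be its point nearest to $\pi\phi^t(z)$. Then
\begin{equation}\label{E:cocycle}
c_{\phi^t(z)}=c_z\big(\,\cdot+b(t,z)\big),\qquad b(s+t,z)=b(s,\phi^t(z))+b(t,z).
\end{equation}
By \eqref{E:QG} we have $|b(t,z)|\geq|t|/(2C)-D-2R$. Also $b(t,z)$ is continuous in $t$ and tends to $+\infty$ with $t$. Hence
\begin{equation}\label{E:b}
b(t,z)\geq1\qquad\text{for all }t\geq t_0:=2C(D+2R+1).
\end{equation}

The map $z\mapsto\dot c_z(0)$ is continuous, and hence so is $b$. To see this let $z_k\to z$. The points $c_{z_k}(0)$ are bounded, so it suffices to identify any limit $c$ of the geodesics $c_{z_k}$. The curve $\pi\phi^t(z)$ stays within $R$ of $c$, the point of $c$ nearest to $\pi(z)$ is $c(0)$, and \eqref{E:b} shows that $c$ has the right orientation. So $c=c_z$.

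\step{2} We define $F$ on $\Lambda$ and show that it is injective.

Put
\[
m(t,z)=\frac1{t_0}\int_t^{t+t_0}b(s,z)\,ds,\qquad \tilde F(z)=\dot c_z\big(m(0,z)\big).
\]
The map $\tilde F:\Ltilde\to\Stilde_g$ is continuous and $\Gamma$-equivariant. By \eqref{E:cocycle} we have $m(t,z)=b(t,z)+m(0,\phi^t(z))$. With \eqref{E:b} this gives
\[
\tilde F(\phi^t(z))=\dot c_z\big(m(t,z)\big),\qquad \partial_tm(t,z)=\frac{b(t_0,\phi^t(z))}{t_0}\geq\frac1{t_0}.
\]
So $\tilde F$ maps the trajectory of $z$ bijectively onto $\dot c_z$, preserving orientation. Since $m(0,\cdot)$ is bounded, this trajectory shadows $c_z$. Two trajectories with the same image under $\tilde F$ are thus parallel, and they coincide by (i). So $\tilde F$ is injective. By equivariance it descends to a continuous injection $F:\Lambda\to S_g$.

\step{3} We show that $F(\Lambda)=S_g$.

Let $\sigma\in\Gamma$ be non-trivial. By Corollary \ref{C:period} there are $z\in\Ltilde$ and $T>0$ with $\phi^T(z)=\sigma z$. Then $c_z$ is the oriented axis of $\sigma$. So the compact set $F(\Lambda)$ contains all closed orbits of $\phi_g^t$, and these are dense.

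\step{4} We show that $\Lambda=S$.

By Steps 2 and 3, $F:\Lambda\to S_g$ is a homeomorphism. Its inverse is a continuous injection of $S_g$ into the manifold $S$, which has the same dimension. By invariance of domain, $\Lambda$ is open in $S$. It is also closed and $S$ is connected, so $\Lambda=S$. This proves (ii) and the last two assertions of the theorem.

\step{5} We show that (ii) implies (i).

The kernels of $\pi_1(S)\to\Gamma$ and $\pi_1(S_g)\to\Gamma$ are cyclic, and trivial if $n\geq3$. Since $\Gamma$ has no non-trivial cyclic normal subgroup, $F_*$ maps one kernel onto the other. So $F$ lifts to a homeomorphism $\Stilde\to\Stilde_g$ which is equivariant with respect to an automorphism of $\Gamma$. By cocompactness, this lift takes pairs of points at bounded distance to pairs at bounded distance. It therefore takes parallel trajectories to trajectories over parallel geodesics. Parallel geodesics agree up to time shift, so (i) holds.
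\end{proof}

\section{Two examples}\label{S:examples}
In this section $M$ is orientable. Both examples are obtained by changing the contact form on $S_g$ near one closed orbit. We identify the resulting hypersurfaces radially with $S_g$.

\subsection{Coordinates near a closed geodesic}
Let $\sigma\in\Gamma$ be primitive, with axis $a:\R\to\Mtilde$, so that $\sigma a(t)=a(t+\ell)$. As $s\to-\infty$, the functions $\theta_s=d(\cdot,a(s))+s$ converge in $C^1_{\rm loc}$ to a Busemann function $\theta$, with $\theta(a(t))=t$ and $\theta\circ\sigma=\theta+\ell$. The graph of $d\theta$ is the weak unstable manifold $W^u\subset\Stilde_g$ of $\dot a$. It is smooth, and it is the union of the trajectories with backward endpoint $a(-\infty)$.

By orientability, the normal bundle of $a$ has a $\sigma$-invariant orthonormal frame. This gives normal coordinates $x\in\R^{n-1}$, where $|x|$ is the distance to the axis. Near the axis, $(\theta,x)$ are coordinates on $\Mtilde$. Each point of $\Stilde_g$ near $\dot a$ is a positive multiple of a unique covector $d\theta+y\,dx$. In the coordinates $(\theta,x,y)$ the contact structure is $\ker(d\theta+y\,dx)$, and
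\[
W^u=\{y=0\},\qquad \dot a(t)=(t,0,0),\qquad \sigma(\theta,x,y)=(\theta+\ell,x,y).
\]
The quotient by $\sigma$ of a thin tube around $\dot a$ embeds in $S_g$. So any $\sigma$-invariant construction supported in this tube extends $\Gamma$-equivariantly.

\subsection{A divergent flow that is not coarsely minimal}
\begin{proof}[Proof of Theorem \ref{T:intro not CM}]
A function $K(x,y)$ generates the contact flow
\[
\dot x=K_y,\qquad\dot y=-K_x,\qquad\dot\theta=K-y\cdot K_y.
\]
Fix small non-zero $x_0,y_0\in\R^{n-1}$. Let $K=\kappa-x_0\cdot y-y_0\cdot x$ near the segment from $(x_0,0)$ to $(0,y_0)$, and cut $K$ off so that its support is small and misses the origin. For a suitable constant $\kappa$, the time-one map $\psi$ satisfies
\[
\psi(\theta,x_0,0)=(\theta+1,0,y_0).
\]
Near these points it maps $W^u$ into $\{y=y_0\}$. It is the identity near $\dot a$. Let $S$ be the hypersurface with contact form $\psi_*\lambda$. Its Reeb flow is $\psi\circ\phi^t_g\circ\psi^{-1}$, which is divergent by Theorem \ref{T:main} and has $\dot a$ as a trajectory.

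Let $V_t$ be the fiber over $a(t)$. Inside the tube it is given by $\theta=t$, $x=0$. So $\psi^{-1}(V_t)$ meets $W^u$ transversally at $w_t=(t-1,x_0,0)$. A transverse intersection of complementary dimensions cannot be removed by a $C^0$-small perturbation. Hence, for all $t\in[0,\ell]$ and all sufficiently negative $s$, the graph of $d\theta_s$ meets $\psi^{-1}(V_t)$ at a point $w$, and $d(w,w_t)\to0$ uniformly in $t$ as $s\to-\infty$.

The point $w$ is the end of a geodesic chord that starts in $V_s$ and has length
\[
\theta_s(\pi(w))-s=t-s-1+o(1).
\]
The initial angle between this chord and $a$ tends to zero, so its initial point is fixed by $\psi$. Its image under $\psi$ is therefore a Reeb chord in $\Stilde$ from $V_s$ to $V_t$ of action less than $t-s$. By periodicity, no sufficiently long segment of $\dot a$ minimizes action. So the flow is not coarsely minimal.
\end{proof}

\subsection{A geodesic that is not shadowed}
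We now prove Theorem \ref{T:intro plug}, so $n\geq3$. We break one trajectory of $W^u$ with a plug in the style of Wilson \cite{Wi}. See \cite{Gi} for Hamiltonian plugs and \cite{GRZ} for trapped Reeb orbits. Our plug winds once around the closed geodesic, and its ends are only required to match along $W^u$.

Choose a geodesic $c$ with $c(-\infty)=a(-\infty)$ which is forward asymptotic to a lift of a geometrically different closed geodesic. In $S_g$, each forward ray of $\dot c$ has positive distance from the closed orbit below $\dot a$. In backward time $\dot c$ converges to $\dot a(\R)$. So there is $\epsilon_1>0$ such that $\dot c(\R)$ has distance greater than $2\epsilon_1$ from all other $\Gamma$-translates of $\dot a(\R)$.

\subsubsection*{The box}
The distance to the axis is a convex function along geodesics. On $W^u\setminus\dot a(\R)$ it is positive and tends to zero in backward time, so it has positive derivative there. Thus, for small $r>0$, the geodesic $c$ crosses the cylinder $Z=\{|x|=r\}$ transversally, say at $x=x_0$. Near the line $\{x=x_0,\,y=0\}$, the unit covectors based on $Z$ form a section of $\phi_g^t$. Restricting covectors identifies this section with an open subset of $T^*Z$, and $\lambda$ with the Liouville form.

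Choose coordinates $q\in\R^{n-2}$ on the sphere $\{|x|=r\}$ near $x_0$, and write covectors on $Z$ as $(d\theta+p\,dq)/E$. Together with the flow time $t$ from the section, this gives flow box coordinates in which
\[
\lambda=dt+\frac{d\theta+p\,dq}{E},\qquad W^u=\{E=1,\ p=0\}.
\]
Given a small $\delta>0$, translate $q$ so that $|q|^2/2=\delta$ at $x_0$. Put
\[
J=\tfrac12\big(|q|^2+|p|^2\big),\qquad\vartheta=\theta+\tfrac12\,p\cdot q,\qquad\B=\{|t|\leq2\delta,\ |E-1|\leq\delta,\ J\leq2\delta\}.
\]
The trajectory $\dot c$ crosses $\B$ with $E=1$ and $J=\delta$. By convexity a geodesic crosses $Z$ outwards at most once, so each trajectory of $\phi^t_g$ meets $\B$ in at most one segment. Given $\eta\in(0,\epsilon_1)$, we choose first $r$ and then $\delta<\eta$ so small that each point of $\B$ lies within $\eta$ of $\dot a(\vartheta)$.

\subsubsection*{The plug}
We use the rescaled variables $(\bar t,\bar e,\bar J)=(t,E-1,J)/\delta$ and the points $b_\pm=(\pm1,0,1)$. Choose smooth functions as follows.
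\begin{itemize}
\item $\chi(\bar t,\bar e,\bar J)$ is the sum of two equal, radially non-increasing bump functions of radius $1/4$ centered at $b_\pm$. Near $b_\pm$, the function $1-\chi$ is the squared distance to $b_\pm$.
\item $v(\bar t,\bar e)\in[-1,1]$ has compact support in $(-2,2)\times(-1,1)$. It is odd in $\bar t$ and even in $\bar e$, and it equals $\pm1$ on the disc of radius $1/2$ about $(\pm1,0)$.
\item $\rho(\bar J)=\bar J\,k(1-1/\bar J)$, where $k(s)=s$ near $0$ and $|k'|\leq1$. The support of $k$ is so small that $\rho$ has compact support in $(0,2)$ and $|\rho|\leq\delta^2$.
\end{itemize}
Here $\chi$ and $v$ do not depend on $\delta$, and $\rho-\bar J\rho'=-k'$. Define
\[
H=1+(E-1)(1-\chi)+\rho v,
\]
which equals $E$ near $\partial\B$. Let $S$ be the hypersurface whose contact form is $(E/H)\lambda$ on $\B$ and its translates, and $\lambda$ elsewhere. As $\delta\to0$ it converges to $S_g$ in $C^0$. On $\B$ the new form is $\big(d\vartheta+E\,dt+\frac12(p\,dq-q\,dp)\big)/H$, with Reeb equations
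\begin{equation}\label{E:Reeb}
\dot t=H_E,\qquad\dot E=-H_t,\qquad(\dot q,\dot p)=H_J\cdot(p,-q),\qquad\dot\vartheta=H-EH_E-JH_J.
\end{equation}
Both $H$ and $J$ are conserved. Trajectories can enter $\B$ only at $t=-2\delta$ and leave only at $t=2\delta$.

\begin{lemma}\label{L:plug}
For small $\delta$ the following hold.
\begin{enumerate}
\item[(a)] On $\B$ we have $\dot t\geq0$, with equality only at $b_\pm$, and $\dot\vartheta+2\dot t\geq0$.
\item[(b)] A trajectory that enters $\B$ on $W^u$ and later leaves $\B$ has $J\neq\delta$, and it leaves on $W^u$.
\item[(c)] A trajectory that lies in $\B$ for all negative times and later leaves $\B$ is bounded in backward time.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $\bar e\chi_{\bar e}\leq0$, and $v_{\bar e}=0$ on the support of $\chi$. Hence
\[
H_E=1-\chi-\bar e\chi_{\bar e}+\delta^{-1}\rho v_{\bar e}\geq\tfrac12(1-\chi),
\]
and $H_E$ vanishes exactly at $b_\pm$. Moreover $|\bar e\chi_{\bar J}|$ is bounded by a constant times $1-\chi$, so
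\[
H-JH_J=1-k'v+\delta\bar e\,(1-\chi+\bar J\chi_{\bar J})\geq-O(\delta)\,H_E.
\]
Since $E\leq1+\delta$, it follows that $\dot\vartheta\geq-2H_E$.

(b) The set $\{H=1,\,J=\delta\}$ is $\{E=1,\,J=\delta\}$. On it
\begin{equation}\label{E:line}
\dot t=1-\chi,\qquad\dot\vartheta=1-v-\dot t.
\end{equation}
A trajectory in this set cannot pass $b_\pm$. A trajectory entering on $W^u$ has $H=1$, so if it leaves then $J\neq\delta$.

The involution $(t,E,q,p)\mapsto(-t,2-E,q,p)$ is symplectic and sends $H$ to $2-H$. So it reverses the flow of the first three equations in \eqref{E:Reeb}. At $t=0$ we have $H=E$, so our trajectory passes through a fixed point of the involution. It therefore leaves with the same $(E,q,p)$ with which it entered.

(c) By (a), the $\alpha$-limit set of the motion in $(\bar t,\bar e,\bar J)$ is contained in $\{b_\pm\}$. So $H=1$ and $J=\delta$, and \eqref{E:line} applies. As the trajectory leaves $\B$, it satisfies $\bar t>1$ and tends to $b_+$ in backward time. Near $b_+$ we have $\dot\vartheta=-\dot t$, so $\vartheta$ stays bounded.
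\end{proof}

\begin{proof}[Proof of Theorem \ref{T:intro plug}]
Suppose a Reeb trajectory $\gamma$ in $\Stilde$ shadows $c$. We first show that, if $\eta$ was chosen small enough, $\gamma$ meets no translate of $\B$ other than $\B$.

Define a parameter $s$ along $\gamma$ by $\dot s=1$ outside the translates of $\B$, and $\dot s=\dot\vartheta+2\dot t$ inside them. It is non-decreasing by Lemma \ref{L:plug}(a). During a passage through $\B$, the increments of $s$ and $\vartheta$ differ by at most $8\delta$, and $\gamma$ is $\eta$-close to $\dot a(\vartheta)$. On leaving, $\gamma$ follows a geodesic trajectory that does not return to $\B$ and stays $O(\eta)$-close to $\dot a$ for unit time. So $s$ increases by more than $1$ between successive passages. It follows that
\[
d\big(z_2,\phi_g^{s_2-s_1}(z_1)\big)=O(\eta)
\]
whenever $z_1,z_2$ are points of $\gamma$ with parameters $s_1\leq s_2\leq s_1+1$. The implied constant does not depend on $r$ or $\delta$. Since $\gamma$ is unbounded in both directions, so is $s$. Thus $\gamma$ is an $O(\eta)$-pseudo-orbit of $\phi^t_g$. By the shadowing lemma for Anosov flows \cite{FH}, for small $\eta$ it stays within $\epsilon_1$ of a geodesic trajectory with the same ordered endpoints. That trajectory must be $\dot c$, and the choice of $\epsilon_1$ proves our claim.

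So $\gamma$ follows the geodesic flow outside $\B$. It must meet $\B$, since otherwise it would be $\dot c$, which does. It lies in $\B$ during a single interval of time. This interval is bounded above because $c$ moves arbitrarily far from the axis, and bounded below by Lemma \ref{L:plug}(c).

Before this interval, $\gamma$ is a geodesic ray with backward endpoint $a(-\infty)$, so it enters $\B$ on $W^u$. By Lemma \ref{L:plug}(b) it leaves on $W^u$ with $J\neq\delta$. The geodesic through the exit point then has the same two endpoints as $c$, so it is $c$. But $\dot c$ crosses $\B$ with $J=\delta$, a contradiction.
\end{proof}

\appendix
\section{Expansiveness of divergent flows}\label{S:appendix}

\begin{proof}[Proof of Proposition \ref{P:expansive}]
Curves that are uniformly close in $S$ have uniformly close lifts, so we work in $\Stilde$.

Fix a small $\rho\in(0,r_0)$. Call a continuous function $u:\R\to\R$ \textbf{adapted} to a pair of trajectories $(\gamma,\gamma')$ if $\gamma'(u(t))\in\Sigma_{\gamma(t)}(\rho)$ for all $t$. Then $\tau(\gamma(t),\gamma'(u(t)))=0$. On the diagonal, the derivatives of $\tau$ along the flow in its two arguments are $1$ and $-1$. So for small $\rho$ the implicit function theorem shows that $u$ is smooth with
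\begin{equation}\label{E:slope}
\tfrac12\leq u'\leq2.
\end{equation}
In particular $\gamma$ and $\gamma'$ are parallel, so they agree up to time shift. Two functions adapted to the same pair either coincide or differ everywhere by more than $r_0$.

\step{1} We rule out long sequences of small transverse steps.

For $z=\gamma(0)$ let $Y(z)$ be the set of all points $\gamma'(u(0))$ obtained in this way. It is contained in $\gamma(\R)\cap\Sigma_z(\rho)$, so it is countable. By \eqref{E:slope} and the Arzel\`a--Ascoli theorem, the set $\{(z,y):y\in Y(z)\}$ is closed. We claim that for some $\eta>0$:
\begin{quote}
$(*)$\quad For every $z$, each finite sequence in $Y(z)$ that starts at $z$ and has steps of size at most $\eta$ stays in $\Sigma_z(\rho/2)$.
\end{quote}
Otherwise let $\eta\to0$, translate by $\Gamma$, and take a Hausdorff limit of such sequences. The limit is a connected subset of some $Y(z)$ of diameter at least $\rho/2$. Such a set is uncountable, which is a contradiction.

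\step{2} We iterate a time lag.

Let $\gamma,\gamma',h$ be as in the proposition, where $\epsilon_0$ is small compared with $\eta$, $\rho$ and $r_0$. The constants in $O(\epsilon_0)$ below depend only on the flow and on $\tau$. For a function $w$ put
\[
\overline w(t)=w(t)+\tau\big(\gamma(t),\gamma'(w(t))\big)
\]
when this is defined. The function $u=\overline h=h+O(\epsilon_0)$ is adapted. After absorbing a time shift into $h$ we may therefore assume $\gamma'=\gamma$. Then $d(\gamma(t),\gamma(u(t)))=O(\epsilon_0)$ for all $t$, and it suffices to prove $u=\mathrm{id}$. Suppose not. Then $u-\mathrm{id}$ has constant sign and absolute value greater than $r_0$.

Put $u_0=\mathrm{id}$ and $u_{j+1}=\overline{u\circ u_j}$. We show by induction that $u_j$ is adapted, with $\gamma(u_j(t))\in\Sigma_{\gamma(t)}(\rho/2)$ for all $t$. Given this for $j$, the point $\gamma(u(u_j(t)))$ is $O(\epsilon_0)$-close to $\gamma(u_j(t))$. Hence
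\begin{equation}\label{E:left}
u_{j+1}=u\circ u_j+O(\epsilon_0)
\end{equation}
is adapted, and $d(\gamma(u_j(t)),\gamma(u_{j+1}(t)))\leq\eta$. Applying $(*)$ to the points $\gamma(u_i(t))\in Y(\gamma(t))$, $0\leq i\leq j+1$, completes the induction.

\step{3} We find a bounded half-trajectory.

The point $\gamma(u_j(u(t)))$ lies in $\Sigma_{\gamma(u(t))}(\rho/2)$, and $\gamma(u(t))$ is $O(\epsilon_0)$-close to $\gamma(t)$. So $\overline{u_j\circ u}=u_j\circ u+O(\epsilon_0)$ is also adapted. We claim that it equals $u_{j+1}$. This is clear for $j=0$. If it holds for $j-1$, then \eqref{E:left} and \eqref{E:slope} give
\[
\overline{u_j\circ u}=u\circ u_{j-1}\circ u+O(\epsilon_0)=u\circ u_j+O(\epsilon_0)=u_{j+1}+O(\epsilon_0),
\]
with constants independent of $j$. Adapted functions this close coincide, which proves the claim.

Thus $u_{j+1}(0)=u_j(u(0))+O(\epsilon_0)$. So every time $s$ between $u_j(0)$ and $u_{j+1}(0)$ is within $O(\epsilon_0)$ of $u_j(t)$ for some $t$ between $0$ and $u(0)$, and then $d(\gamma(s),\gamma(t))\leq\rho$. On the other hand, by \eqref{E:left} the sequence $u_j(0)$ is monotone with steps greater than $r_0/2$. Hence $\gamma$ is bounded in forward time or in backward time. This contradicts Lemma \ref{L:basic}(a).
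\end{proof}

\end{document}
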